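\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fm}{\mathfrak m}
\newcommand{\sW}{\mathsf W}
\newcommand{\bM}{\mathbf M}
\newcommand{\bV}{\mathbf V}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\half}{\tfrac12}
\newcommand{\GT}{\mathrm{GT}}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
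\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Frac}{Frac}

\begin{document}
\title{Gelfand--Tsetlin modules over orthogonal Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the simple Gelfand--Tsetlin modules over $\so_n$, for every $n$ and every
character of the Gelfand--Tsetlin subalgebra, however singular. They correspond to the simple
summands of Springer-type modules over the Weyl algebra of an orthosymplectic quiver, and
their Gelfand--Tsetlin multiplicities are the multiplicities of these summands. The whole
category is described by non-negatively graded $\Ext$-algebras. Such results were known for
$\mathfrak{gl}_n$. As an application we obtain a sharp bound in the problem of lifting maximal
ideals for $U(\so_n)$. The main tool is a rigidity theorem for twisted Galois orders.
\end{abstract}

\maketitle

\section{Introduction}

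All algebras and varieties in this paper are defined over $\C$.

Gelfand--Tsetlin theory studies an algebra $U$ through a large commutative subalgebra $\Gamma$
\cite{DFO}. Its basic problem is to find the simple $U$-modules in which a given character of
$\Gamma$ occurs, together with the multiplicities of the characters. The Galois orders of
Futorny and Ovsienko \cite{FO1}, \cite{FO2} were designed for this problem, with Ovsienko's
finiteness theorem for $\mathfrak{gl}_n$ \cite{Ov} as the model. Futorny and Schwarz \cite{FS}
brought several algebras of invariant differential operators into this framework, and so
obtained freeness over $\Gamma$ and finiteness of the lifting of maximal ideals.

For $\mathfrak{gl}_n$ the problem was solved by Kamnitzer, Tingley, Webster, Weekes and Yacobi
\cite{KTWWY}. Webster \cite{We} extended the solution to the Coulomb branches of \cite{BFN},
which are attached to symplectic representations of the form $N\oplus N^*$. The other classical
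Gelfand--Tsetlin chain, $\so_2\subset\so_3\subset\dots\subset\so_n$ \cite{GT}, is not covered by
these results. Mazorchuk \cite{Ma} and Disch \cite{Di} constructed generic modules for it, but
we know of no classification for singular characters. The difficulty is that the relevant
symplectic representation has no invariant Lagrangian subspace. As a result the Weyl group
action in the Gelfand--Tsetlin formulas is twisted, and the usual constructible sheaves on $N$
are not available. In this paper we solve the problem for $\so_n$.

Let $n\geq 3$ and $U=U(\so_n)$, and let $\Gamma$ be generated by the centers of the algebras
$U(\so_k)$, $2\leq k\leq n$. Put $r_k=\lfloor k/2\rfloor$ and $V_k=\C^{2r_k}$. Let $G_k$ be the
Langlands dual of $SO_k$, that is, $SO(V_k)$ for even $k$ and $Sp(V_k)$ for odd $k$. Denote by
$T$ the diagonal torus of $\prod_kG_k$, by $\ft=\bigoplus_k\C^{r_k}$ its Lie algebra and by
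$W=\prod_kW_k$ the Weyl group. The components $x_k=(x_{k,i})_i$ of $x\in\ft$ are its
\emph{rows}, and $W_x$ is its stabilizer in $W$. The Harish-Chandra isomorphisms identify
$\Gamma$ with $\C[\ft]^W$. Let $\Lambda\subset\ft$ be the lattice of integral vectors with
zero $n$-th row.

A \emph{Gelfand--Tsetlin module} is a $U$-module $M$ on which $\Gamma$ acts locally finitely. We
write $M_x$ for the generalized eigenspace of the character given by $x\in\ft$. For
$\gamma\in\ft$, the category $\GT_\gamma$ consists of those $M$ for which $M_x=0$ unless
$x\in W(\gamma+\Lambda)$. Every Gelfand--Tsetlin module is a direct sum of modules from these
categories.

Fix $\gamma$ and put $\sigma=\exp(2\pi\sqrt{-1}\,\gamma)\in T$. Define
\[
G=\prod_{k<n}Z_{G_k}(\sigma_k)\times Z_{G_n}(\gamma_n),\qquad
\bV=\bigoplus_{k=2}^{n-1}V_k\otimes V_{k+1},\qquad
\bM=\ker(\sigma+1)\subset\bV .
\]
Then $\bM$ is a symplectic $G$-module. Let $\cW\supset\bM$ be its Weyl algebra. At a point
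$x\in\gamma+\Lambda$ the roots of $G$ take values in $\Z$ and the weights of $\bM$ take values in
$\half+\Z$. The roots with $\alpha(x)\geq0$ define a parabolic subgroup $P_x$ of the identity
component $G^\circ$. The weights with $\mu(x)>0$ define a $P_x$-stable Lagrangian subspace
$\bM_x^+$. Set
\[
\delta_x=\cW/\cW\bM_x^+,\qquad \cS_x=\Av_{P_x}^G\delta_x .
\]
Thus $\cS_x$ is the de Rham direct image, along $G/P_x$, of the family of translates of
$\delta_x$. It is a finite direct sum of shifted simple $G$-equivariant $\cW$-modules
(Proposition \ref{prop-decomp}). Let $[\cS_x:L]$ be the total multiplicity of the shifts of $L$
in $\cS_x$. Let $\Pi_\gamma$ be the set of isomorphism classes of simple $L$ that occur in some
$\cS_x$. It is finite, since there are finitely many pairs $(P_x,\bM_x^+)$.

Our principal result is the following classification.

\begin{theorem}\label{thm-main1}
For every $\gamma\in\ft$ there is a bijection $L\mapsto M(L)$ from $\Pi_\gamma$ onto the set of
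isomorphism classes of simple modules in $\GT_\gamma$, such that
\[
\dim M(L)_x=[\cS_x:L]\qquad\text{for all }x\in\gamma+\Lambda .
\]
\end{theorem}

It comes from a description of the whole category.

\begin{theorem}\label{thm-main2}
The algebra $\mathbf E=\bigoplus_{L,L'\in\Pi_\gamma}\Ext^*_G(L,L')$ is non-negatively graded,
with $\mathbf E_0=\C^{\Pi_\gamma}$. The category $\GT_\gamma$ is equivalent to the category of
$\mathbf E$-modules on which $\mathbf E_{>0}$ acts locally nilpotently.
\end{theorem}

The next theorem is the orthogonal counterpart of the bound $1!\,2!\cdots(n-1)!$ of Futorny and
Ovsienko \cite{FO2}.

\begin{theorem}\label{thm-main3}
For every $x\in\ft$,
\[
1\leq\sum_M\dim M_x\leq|W_2|\,|W_3|\cdots|W_{n-1}|,
\]
where $M$ runs over the isomorphism classes of simple Gelfand--Tsetlin modules. The upper bound
is attained for every $n$.
\end{theorem}

The parametrization in Theorem \ref{thm-main1} is geometric, as in Springer theory. We do not
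give a closed combinatorial description of $\Pi_\gamma$ in general. Two cases are worked out at
the end of the paper.

In Section \ref{sec-orders} we define a twisted local version of Galois orders and prove that
such an order is determined by combinatorial data. In Section \ref{sec-Weyl} we show that the
$\Ext$-algebra of the modules $\cS_x$ gives an order of this kind. In Section \ref{sec-so} we show
the same for the completions of $U$ and deduce the theorems. Rigidity allows us to compare the two
algebras without computing the twist on the geometric side.

The plan of completing $U$ and comparing it with an $\Ext$-algebra, and the passage to a flag
order, follow Webster \cite{We}. Reading simple modules off the decomposition theorem goes back to
Ginzburg \cite{CG}, and the description of an algebra by conditions in codimension one to
\cite{GKV}. The pair $(\prod G_k,\bV)$ is the orthosymplectic quiver of Gaiotto and Witten
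\cite{GW}. Coulomb branches for such representations are constructed in \cite{BDFRT} and
\cite{Te}; we do not use these constructions.

\section{Twisted Galois orders}\label{sec-orders}

Let $\sW$ be a finite group of linear transformations of $\ft$ preserving a real form, and let
$\sW^\circ$ be the subgroup generated by its reflections. We assume that
$\sW=\sW^\circ\rtimes\langle u_j\mid j\in J\rangle$, where the $u_j$ are commuting involutions.
Let $\Phi$ contain one linear equation $\alpha$ for each reflection hyperplane. Fix also
\begin{itemize}
\item a finite $\sW$-stable set $\Psi$ of real linear hyperplanes, none of which is a reflection
hyperplane;
\item a free $\sW$-set $\Xi$ with a base point $\xi_0$, and a $\sW$-equivariant choice, for each
$\xi\in\Xi$, of a side of every hyperplane in $\Psi$.
\end{itemize}
It thus makes sense to say that a hyperplane separates $\xi$ from $\eta$. Let $S$ be either
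$\C[\ft]$ or its completion at $0$, and let $Q=\Frac S$. Localizations of bimodules are taken on the
left.

\begin{definition}
A \emph{system} $\cL$ consists of free rank one $S$-modules $\cL(\xi,\eta)$, $\xi,\eta\in\Xi$, with
$\cL(\xi,\xi)=S$, associative unital $S$-bilinear products, and a semilinear action
$w:\cL(\xi,\eta)\to\cL(w\xi,w\eta)$ of $\sW$ which respects the products. We require that
\begin{equation}\label{eq-product}
\cL(\xi,\eta)\,\cL(\eta,\zeta)=\pi\,\cL(\xi,\zeta),
\end{equation}
where $\pi$ is the product of the equations of the hyperplanes in $\Psi$ that separate $\eta$ from
both $\xi$ and $\zeta$.
\end{definition}

A system defines a skew category $\cL*\sW$ with set of objects $\Xi$:
\[
(\cL*\sW)(\xi,\eta)=\bigoplus_{w\in\sW}\cL(\xi,w\eta)\,w,\qquad (aw)(bv)=a\,w(b)\,wv .
\]
We call $\cL$ \emph{separated} if there are generators $z_j$ of $\cL(\xi_0,u_j\xi_0)$, $j\in J$,
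such that the elements $z_ju_j$ commute with each other.

\begin{definition}
A \emph{twisted Galois order} over $\cL$ is a subcategory $H$ of $Q\otimes_S(\cL*\sW)$ such that
\begin{itemize}
\item[(O1)] $H\supset\cL*\sW$, and each $H(\xi,\eta)$ is a finitely generated free left $S$-module;
\item[(O2)] $H_{\mathfrak p}=(\cL*\sW)_{\mathfrak p}$ for every height one prime $\mathfrak p$ of $S$
other than the primes $(\alpha)$, $\alpha\in\Phi$;
\item[(O3)] $H_\alpha\neq(\cL*\sW)_\alpha$ for every $\alpha\in\Phi$.
\end{itemize}
\end{definition}

The shape of $H$ at a reflection hyperplane is forced.

\begin{lemma}\label{lem-local}
Suppose that $H$ satisfies {\rm(O1)} and {\rm(O3)}. Let $\alpha\in\Phi$ correspond to the
reflection $s$, and let $\xi\in\Xi$. There is a generator $\theta$ of $\cL(\xi,s\xi)_\alpha\,s$,
unique modulo $\alpha$, such that for all $\eta$
\[
H(\xi,\eta)_\alpha=\bigoplus_{w\in\langle s\rangle\backslash\sW}
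\bigl(S_\alpha+S_\alpha\,\alpha^{-1}(1-\theta)\bigr)\,\cL(\xi,w\eta)\,w .
\]
Moreover $\theta^2\equiv1\pmod\alpha$. In particular,
$H(\xi,\eta)_\alpha/(\cL*\sW)(\xi,\eta)_\alpha$ has length $|\sW|/2$.
\end{lemma}

\begin{proof}
On the summand indexed by $w$, right multiplication by $f\in S$ is left multiplication by $w(f)$.
Two elements $v,w$ induce the same map $S\to S/\alpha$ only if $v\in\langle s\rangle w$. By the
Chinese remainder theorem, $H(\xi,\eta)_\alpha$ is the direct sum of its parts supported on the
cosets $\langle s\rangle w$. Let $B$ be the part of $H(\xi,\xi)_\alpha$ supported on $\{1,s\}$. It is
a ring, finite as an $S_\alpha$-module, so $B\cap Q=S_\alpha$.

By \eqref{eq-product}, a generator of $\cL(\xi,w\eta)w$ is invertible up to equations of
hyperplanes in $\Psi$, and these act invertibly on both sides of $H_\alpha$. Hence the part
supported on $\langle s\rangle w$ equals $B\,\cL(\xi,w\eta)w$, and the rings $B$ for different $\xi$
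are conjugate. Let $z$ generate $\cL(\xi,s\xi)_\alpha s$. Then $z^2\in S_\alpha^\times$, and
$B\neq S_\alpha+S_\alpha z$ by (O3).

Let $c=f+gz\in B$, with $f,g\in Q$. Then $\alpha c+c\alpha=2\alpha f$ and
$(\alpha c-c\alpha)z=2\alpha gz^2$ lie in $B\cap Q$, so $f$ and $g$ have at most simple poles. Also,
if one of them is regular, then so is the other. Therefore
$B=S_\alpha+S_\alpha\,\alpha^{-1}(1-\theta)$ for a generator $\theta$, unique modulo $\alpha$.
Finally, $(\alpha^{-1}(1-\theta))^2=\alpha^{-2}(1-\theta^2)$ lies in $B\cap Q$.
\end{proof}

The following rigidity statement connects the two halves of the paper.

\begin{theorem}\label{thm-rigid}
Let $S$ be complete. Let $H$ and $H'$ be twisted Galois orders over separated systems $\cL$ and
$\cL'$ with the same data $\sW,\Psi,\Xi$. Then there is an isomorphism $H\simeq H'$ which is the
identity on objects and on $S$.
\end{theorem}

\begin{proof}
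Put $\cD(\xi,\eta)=\Hom_S(\cL(\xi,\eta),\cL'(\xi,\eta))$. The rule $(dd')(ab)=d(a)d'(b)$ defines
associative $\sW$-equivariant products on $\cD$. They are isomorphisms
$\cD(\xi,\eta)\otimes_S\cD(\eta,\zeta)\to\cD(\xi,\zeta)$, because the factor $\pi$ in
\eqref{eq-product} is the same for $\cL$ and $\cL'$. So the elements $dw$, where $d$ generates
$\cD(\xi_0,w\xi_0)$, form a group $\widetilde\sW$. It is an extension of $\sW$ by $S^\times$.

A splitting $w\mapsto d_ww$ of this extension gives an isomorphism of systems. Indeed, choose
representatives $\xi_i$ of the orbits in $\Xi$ and generators $c_i$ of $\cD(\xi_0,\xi_i)$, with
$c_0=1$. Put $c_{w\xi_i}=d_w\,w(c_i)$. Then the maps
$c_\xi^{-1}c_\eta:\cL(\xi,\eta)\to\cL'(\xi,\eta)$ respect the products and the action of $\sW$. A free
module is the intersection of its localizations at height one primes. So by (O2) and Lemma
\ref{lem-local}, this isomorphism takes $H$ to $H'$ provided that it takes $\theta_\alpha$ to
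$\theta'_\alpha$ modulo $\alpha$ for each $\alpha\in\Phi$. Here $\theta_\alpha,\theta'_\alpha$ are the
elements of the lemma at $\xi_0$. We construct a splitting with this property.

Let $s$ be the reflection in $\alpha$ and let $\rho_\alpha=\theta'_\alpha/\theta_\alpha$, taken modulo
$\alpha$. Write $\rho_\alpha=f\,ds$, with $ds\in\widetilde\sW$ and $f\in\Frac(S/\alpha)$. We have
$\rho_\alpha^2=1$, and $s$ acts trivially on $S/\alpha$. Hence $f^2$ is a unit of the normal ring
$S/\alpha$, and so is $f$. Let $\fm\subset S$ be the maximal ideal. The group
$\overline\sW=\widetilde\sW/(1+\fm)$ is a central extension of $\sW$ by $\C^\times$, and
$\rho_\alpha$ reduces to an involution $\bar\rho_\alpha\in\overline\sW$ over $s$.

By the uniqueness in Lemma \ref{lem-local}, conjugation by a generator of $\cL(\xi_0,w\xi_0)w$
takes $\theta_\alpha$ to $\theta_{w\alpha}$. The same holds for $\cL'$. Therefore conjugation by any
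lift of $w$ takes $\bar\rho_\alpha$ to $\bar\rho_{w\alpha}$. The Coxeter relations of $\sW^\circ$
follow from the relations $s^2=1$ and the conjugation relations among reflections. Thus the
$\bar\rho_\alpha$ generate a normal subgroup of $\overline\sW$ which maps isomorphically onto
$\sW^\circ$. The quotient by this subgroup is generated by $\C^\times$ and the elements
$(z'_j/z_j)u_j$. These commute, since both systems are separated. An abelian extension by the
divisible group $\C^\times$ splits. Hence $\overline\sW\to\sW$ has a splitting whose image contains
all $\bar\rho_\alpha$.

The group $1+\fm$ is uniquely divisible, so $H^2(\sW,1+\fm)=0$, and the splitting lifts to a
splitting $w\mapsto d_ww$ of $\widetilde\sW$. Write $\rho_\alpha=f\,d_ss$, with $f\in(S/\alpha)^\times$.
Both $\rho_\alpha$ and $d_ss$ are involutions, so $f^2=1$. Since $f\equiv1$ modulo $\fm$, we get $f=1$.
\end{proof}

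\section{Equivariant modules over Weyl algebras}\label{sec-Weyl}

We fix $\gamma$ and return to the group $G$ and the module $\bM$ of the introduction.

\subsection{Combinatorial data}\label{subsec-data}
The group $\widehat W=\Lambda\rtimes W$ acts on $\ft$ by affine transformations, and $t_\lambda$
denotes the translation by $\lambda$. Taking linear parts identifies the stabilizer of $\gamma$ in
$\widehat W$ with $\sW=N_G(T)/T$. The reflections in $\sW$ are those in the roots of $G$, so we may
take for $\Phi$ a set of positive roots.

For $k<n$, the $k$-th factor of $G$ is a product of general linear groups and a group $Sp\times Sp$
(for odd $k$) or $S(O\times O)$ (for even $k$). The last factor is a Levi subgroup. Let $J$ be the set
of even $k<n$ such that $\gamma_k$ has both an entry in $\Z$ and an entry in $\half+\Z$. For $k\in J$,
let $u_k$ change the signs of one coordinate of each of these two kinds. Then
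$\sW=\sW^\circ\rtimes\langle u_k\mid k\in J\rangle$ and $G/G^\circ\simeq(\Z/2)^J$.

Let $\Psi$ be the set of kernels of the weights of $\bM$. The weights have the form
$\pm x_{k,i}\pm x_{k+1,j}$. They have multiplicity one, and none is proportional to a root or to a
coordinate. Put $\Xi=\widehat W$ and $\xi_0=1$, with $\sW$ acting by left multiplication. To
$\xi\in\Xi$ attach the point
\[
x_\xi=\gamma-\xi(0)\in\gamma+\Lambda ,
\]
and give $\xi$ the side of $\ker\mu$ prescribed by the sign of $\mu(x_\xi)$. This choice is
equivariant. Let $d(\xi,\eta)$ be the number of hyperplanes in $\Psi$ separating $\xi$ from $\eta$.

The number $d(\xi,w\xi)$ is even for all $w\in\sW$. Indeed, $w$ is a product of reflections $s$ of
$\ft$ which permute the weights of $\bM$ and take no weight to its negative. For such $s$ and a
real point $\nu$, the map $\mu\mapsto-s\mu$ is an involution without fixed points on the set of
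weights with $\mu(\nu)>0>\mu(s\nu)$.

\subsection{The decomposition theorem}
Decompose each $V_k$ into eigenspaces of $\sigma_k$ (of $\gamma_n$ if $k=n$). This gives
$\bM=\bM'\oplus N\oplus N^*$, where $N$ is a $G$-module and $\bM'$ is a sum of tensor products of two
self-dual modules of even dimension. We use the quantum moment map
$\operatorname{Lie}G\to\cW$ which is the symmetrized quadratic one plus $\half\operatorname{tr}_N$.
The sum of the weights of any $T$-stable Lagrangian subspace of $\bM$ is congruent to the sum of
the weights of $N$ modulo twice the character lattice. It follows that $\delta_x$ is strongly
$P_x$-equivariant: the action of $\operatorname{Lie}P_x$ through the moment map integrates to $P_x$.

For a subgroup $K\subset G$, let $\cC^K$ be the derived category of strongly $K$-equivariant
$\cW$-modules; see \cite{BL} and the appendix of \cite{FG}. We write $\Ext_K^*$ for graded
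morphisms in it, and recall the standard properties that we need. The category has a
$t$-structure for which the forgetful functors are exact and conservative. For $K'\subset K$, the
forgetful functor $\cC^K\to\cC^{K'}$ has a right adjoint $\Av_{K'}^K$, given by the de Rham direct
image along $K/K'$. For $X\in\cC^K$ we have $\Av_{K'}^KX=H^*(K/K')\otimes X$, where $H^*(K/K')$ is
regarded as a $K$-equivariant complex on a point. In particular, the forgetful functor is fully
faithful when $K/K'$ is an affine space.

\begin{proposition}\label{prop-decomp}
The object $\cS_x$ is a finite direct sum of shifts of simple objects of the heart of $\cC^G$.
\end{proposition}

\begin{proof}
Identify $\cW$ with the algebra of differential operators on an affine space $\mathbb A$. The family
of translates of $\delta_x$ is a $D$-module on $G^\circ\times\mathbb A$. It is obtained from
$\mathcal O_{G^\circ}\boxtimes\delta_x$ by an automorphism of the algebra $D(G^\circ)\otimes\cW$, so
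it is simple and holonomic. It descends to a simple holonomic $D$-module on
$G^\circ/P_x\times\mathbb A$, whose direct image to $\mathbb A$ underlies $\Av_{P_x}^{G^\circ}\delta_x$.

We apply Mochizuki's theorem \cite[\S19.4]{Mo}: the direct image of a semisimple algebraic holonomic
$D$-module under a projective morphism of smooth varieties has semisimple cohomology modules and
satisfies the hard Lefschetz theorem. No regularity is required. The Lefschetz operator may be
taken to be the Chern class of an equivariant ample line bundle on $G^\circ/P_x$, and then it is a
morphism in $\cC^{G^\circ}$. By Deligne's criterion \cite{De}, $\Av_{P_x}^{G^\circ}\delta_x$ is the sum of
its shifted cohomology objects in $\cC^{G^\circ}$. These are semisimple, because $G^\circ$ is
connected. Finally, $\Av_{G^\circ}^G$ is exact and preserves semisimplicity.
\end{proof}

\subsection{The $\Ext$-algebra}
Put $R=\C[\ft]=H_T^*(\mathrm{pt})$, with linear functions in degree $2$. The group $\sW$ acts on
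$\cC^T$. For representatives $\xi$ of the $\sW$-orbits in $\Xi$ let $\delta_\xi=\delta_{x_\xi}\in\cC^T$,
and put $\delta_{w\xi}=w\delta_\xi$. Then $\delta_\xi\simeq\delta_{x_\xi}$ for every $\xi$. Define
\[
\cF_\xi=\Av_T^G\delta_\xi,\qquad
\cL(\xi,\eta)=\Ext_T^*(\delta_\eta,\delta_\xi),\qquad
E(\xi,\eta)=\Ext^*_G(\cF_\eta,\cF_\xi).
\]
Let $x=x_\xi$. The Weyl group of the Levi factor of $P_x$ is $W_x$, so $H^*(P_x/T)$ is a sum of
$|W_x|$ shifts of the trivial object. Hence
\begin{equation}\label{eq-copies}
\cF_\xi\ \text{is a direct sum of $|W_x|$ shifts of $\cS_x$.}
\end{equation}

\begin{proposition}\label{prop-Ext}
The modules $\cL(\xi,\eta)$ form a separated system over $R$, and $E$ is a twisted Galois order over
it.
\end{proposition}

\begin{proof}
\emph{Step 1: the system.} A $T$-stable polarization of $\bM$ identifies $\cC^T$ with the
$T$-equivariant derived category of $D$-modules on a vector space. The modules $\delta_\xi$ then
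correspond to the constant perverse sheaves on coordinate subspaces. Hence $\cL(\xi,\eta)$ is free
over $R$ on one generator, of degree $d(\xi,\eta)$. By the K\"unneth formula, \eqref{eq-product}
reduces to the case of a line of weight $\mu$. There the two generators between the constant sheaf
and the skyscraper at $0$ compose to the Euler class $\pm\mu$. So $\cL$ is a system.

Write $\bM=\bigoplus_{k\text{ even}}\bM_k$, where $\bM_k=\bM\cap V_k\otimes(V_{k-1}\oplus V_{k+1})$ and
$V_1=V_{n+1}=0$. Accordingly, $\delta_{\xi_0}$ is an exterior tensor product. For $k\in J$, the $k$-th
factor of $G$ acts only on $\bM_k$. So we may take for $z_k$ a class on the $k$-th tensor factor,
pulled back from the equivariant $\Ext$ for the torus of the rows $k-1,k,k+1$. It is fixed by $u_l$
for $l\neq k$, and its degree $d(\xi_0,u_k\xi_0)$ is even. Therefore the elements $z_ku_k$ commute.

\emph{Step 2: freeness.} Choose Borel subgroups $T\subset B\subset P_{x_\xi}$ and
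$T\subset B'\subset P_{x_\eta}$. Then $\cF_\eta=\Av_{B'}^G\delta_\eta$, and
$E(\xi,\eta)=\Ext_B^*(\cF_\eta,\delta_\xi)$ by adjunction. The $B$-orbits on the projective variety
$G/B'$ are affine spaces $B/(B\cap wB'w^{-1})$, $w\in\sW$. Let $\ell_w$ be their dimensions. As an
object of $\cC^B$, $\cF_\eta$ is filtered by the direct images with compact support along these
orbits. The orbit of $w$ contributes to $E(\xi,\eta)$ the module
\[
\Ext^*_{B\cap wB'w^{-1}}(w\delta_\eta,\delta_\xi)[2\ell_w]=\cL(\xi,w\eta)[2\ell_w].
\]
All the numbers $d(\xi,w\eta)$ have the same parity, so the connecting homomorphisms vanish. Thus
$E(\xi,\eta)$ is a free left $R$-module with generators of degrees $d(\xi,w\eta)-2\ell_w$, $w\in\sW$.

\emph{Step 3: the embedding.} The functor $\Av_T^G$ and the natural isomorphisms
$\Av_T^G\circ w\simeq\Av_T^G$ define a functor $\iota:\cL*\sW\to E$. It is linear over
$R^{\sW}=H_G^*(\mathrm{pt})$. After tensoring with $\Frac R^{\sW}$, all objects of $\cL*\sW$ become
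isomorphic, and their endomorphism rings become crossed products of $\Frac R$ and $\sW$. Such rings
are simple. So $\iota$ is injective, and by Step 2 it becomes bijective over $\Frac R$. This proves
(O1).

\emph{Step 4: poles.} Let $\alpha\in\Phi$ have reflection $s$, and let $K\supset T$ be the Levi
subgroup of $G^\circ$ with roots $\pm\alpha$. Choose a real point $\nu\in\ker\alpha$ lying on no
hyperplane of $\Psi$. The module $\delta_\nu$, defined by the signs of the weights at $\nu$, is
$K$-equivariant. So $\Av_T^K\delta_\nu=H^*(K/T)\otimes\delta_\nu$. The equivariant $\Ext$-algebra of
$H^*(K/T)$ is the nil-Hecke algebra $\End_{R^s}(R)$. Hence $\alpha^{-1}(1-s)$ acts on
$\Av_T^G\delta_\nu$. Compose it with the generators of $\Ext_T^*(\delta_\xi,\delta_\nu)$ and
$\Ext_T^*(\delta_\nu,\delta_\xi)$, whose product is prime to $\alpha$. We get an element of
$E(\xi,\xi)$ whose coefficient at $1\in\sW$ has a pole along $\alpha$. This proves (O3).

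\emph{Step 5: no other poles.} By Step 2, the determinant of $\iota$ on $(\cL*\sW)(\xi,\eta)$ is a
homogeneous polynomial on $\ft$ of ordinary degree $\sum_w\ell_w=|\Phi|\,|\sW|/2$. By Lemma
\ref{lem-local}, it is divisible by $\prod_{\alpha\in\Phi}\alpha^{|\sW|/2}$. So it has no other
factors, and this is (O2).
\end{proof}

\section{Orthogonal Lie algebras}\label{sec-so}

\subsection{Freeness}
The dimension estimate in the next proof is, to our knowledge, due to Panyushev and Yakimova
\cite{PY}. We include a short argument.

\begin{proposition}\label{prop-free}
The algebra $\Gamma$ is the tensor product of the centers of the $U(\so_k)$, and $U$ is free as a left
and as a right $\Gamma$-module.
\end{proposition}

\begin{proof}
The centers have together $\sum_kr_k=(\dim\so_n+r_n)/2$ standard generators. It suffices to show that
their symbols form a regular sequence. Their common zero set is the variety $Z_n$ of matrices in
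$\so_n$ all of whose upper left corners are nilpotent. The nilpotent cone has dimension
$\dim\so_n-r_n$ and finitely many orbits. So it is enough to prove that $Z_n$ meets each nilpotent
orbit in an isotropic subvariety. We use induction on $n$, the case $n=2$ being trivial.

Let $\mathcal B_k$ be the flag variety of $SO_k$. The branching from $SO_n$ to $SO_{n-1}$ is
multiplicity free, so $SO_{n-1}$ has finitely many orbits on $\mathcal B_n\times\mathcal B_{n-1}$. The
union of their conormal bundles is isotropic. The Springer map takes this union onto the set of
pairs $(X,-X')$ such that $X$ and its corner $X'\in\so_{n-1}$ are nilpotent. Over each orbit, the
Springer map pulls the Kirillov--Kostant form back to the restriction of the symplectic form of the
cotangent bundle \cite[\S3.3]{CG}. Hence, on the set of $X\in Z_n$ with $X$ and $X'$ in given orbits,
the form of the first orbit is, up to sign, the pullback of the form of the second. It vanishes by
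induction, since $X'\in Z_{n-1}$.
\end{proof}

\subsection{The Gelfand--Tsetlin formulas}
The algebra $U$ is generated by the elements $e_k=E_{k+1,k}-E_{k,k+1}$, $1\leq k<n$. Let
$I_k=\{\pm\varepsilon_{k,i}\}\subset\ft$ be the set of signed basis vectors of the $k$-th row, with
$I_1=\emptyset$. For $a=\pm\varepsilon_{k,i}$ put $x_a=\pm x_{k,i}$. For $a\in I_k$, $k<n$, define
\[
N_a=\prod_{b\in I_{k-1}\cup I_{k+1}}(x_a+x_b+\half),\qquad
d_a=c_a\prod_{b\in I_k\setminus\{\pm a\}}(x_a+x_b),
\]
where $c_a=1$ for even $k$ and $c_a=x_a(x_a+\half)$ for odd $k$. Let $C_k=0$ for even $k$, and
\[
C_k=\sqrt{-1}\,\prod_ix_{k-1,i}\prod_ix_{k+1,i}\Big/\prod_i(x_{k,i}^2-\tfrac14)\qquad\text{for odd }k.
\]

Let $\mathfrak c$ be the open cone given by $x_{k+1,i}>x_{k,i}>x_{k+1,i+1}$ and $x_{k,i}>0$. By a
\emph{deep pattern} we mean a point of $\mathfrak c$, far from its walls, with even rows in $\Z$ and
odd rows in $\half+\Z$. It labels a vector $v_x$ of the Gelfand--Tsetlin basis of a finite dimensional
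simple module, on which $\Gamma$ acts by evaluation at $x$. In these coordinates the classical
formulas (\cite{GT}, \cite[\S18.1]{VK}) read
\begin{equation}\label{eq-GT}
e_kv_x=\sum_{a\in I_k}\pm\frac12\left|\frac{N_a(x)}{d_a(x)\,d_{-a}(x+a)}\right|^{1/2}v_{x+a}+C_k(x)v_x ,
\end{equation}
with the sign $+$ for $a=\varepsilon_{k,i}$ and $-$ for $a=-\varepsilon_{k,i}$. The fraction in
\eqref{eq-GT} is negative at deep patterns. Indeed, its denominator is positive. For
$a=\pm\varepsilon_{k,i}$, its numerator is a product of factors $(x_a+\half)^2-x_b^2$, and exactly $2i-1$
of them are negative.

A \emph{weight hyperplane} is a hyperplane $\mu=c$, where $\mu$ is a weight of $\bV$ and
$c\in\half+\Z$. A \emph{root hyperplane} is the fixed hyperplane of a reflection in $\widehat W$.
Explicitly, it is given by $\alpha=m$ for a root $\alpha$ of $G_k$, where $m\in\Z$ if $k<n$ and $m=0$ if
$k=n$. The two families are disjoint and $\widehat W$-stable.

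Each equation $\ell$ of one of these hyperplanes has constant sign at sufficiently deep patterns. Let
$K=\Frac R$, and let $\widetilde K$ be obtained from $K$ by adjoining all the square roots
$|\ell|^{1/2}$. The lattice $\Lambda$ acts on $\widetilde K$ by $t_\lambda(f)(x)=f(x-\lambda)$. A nonzero
element of $\widetilde K$ cannot vanish at all deep patterns, since its norm does not. So
\eqref{eq-GT} defines a homomorphism $U\to\widetilde K*\Lambda$ which is the inclusion
$\Gamma=R^W\subset\widetilde K$ on $\Gamma$. It is injective, because every nonzero ideal of $U$ meets the
center \cite[4.2.2]{Dix}.

Let $\Delta$ be the product of the positive roots of $\prod G_k$. Then
\[
N_{-a}(x)=N_a(x-a),\qquad |d_{-a}(x)/d_a(x-a)|=|\Delta(x)/\Delta(x-a)| .
\]
After conjugation by $|\Delta|^{-1/2}$, the embedding therefore takes the form
\begin{equation}\label{eq-ek}
e_k=\sum_{a\in I_k}d_{-a}^{-1}\,y_a+C_k,\qquad y_a=\pm\half|N_{-a}|^{1/2}\,t_a .
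\end{equation}
The elements $y_a$ satisfy $y_af=t_a(f)y_a$ for $f\in K$, and
\begin{equation}\label{eq-rel}
y_ay_{-a}=\tfrac14N_{-a},\qquad
y_ay_b=\frac{x_b-x_a+\half}{x_b-x_a-\half}\;y_by_a\quad\text{for $a,b$ in adjacent rows}.
\end{equation}
All other pairs $y_a,y_b$ with $b\neq-a$ commute. The first relation follows from the signs in
\eqref{eq-GT} and the negativity of the fraction there. For the others, compare the squares of the
coefficients and note that the ratio of the coefficients is positive at deep patterns.

For $\lambda\in\Lambda$, let $n_\lambda$ be the product of the equations of the weight hyperplanes
separating $0$ from $\lambda$. Then $n_a$ is proportional to $N_{-a}$. So we may extend the notation by
letting $y_\lambda$ be a nonzero scalar multiple of $|n_\lambda|^{1/2}t_\lambda$. Up to a nonzero scalar,
\begin{equation}\label{eq-yy}
y_\lambda y_{\lambda'}=\pi\,y_{\lambda+\lambda'},
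\end{equation}
where $\pi$ is the product of the equations of the weight hyperplanes that separate $\lambda$ from both
$0$ and $\lambda+\lambda'$. Thus $\cA=\bigoplus_\lambda Ky_\lambda$ is an algebra containing $U$.

\begin{lemma}\label{lem-A}
\begin{itemize}
\item[(i)] The monomials in the $y_a$ of degree $\lambda$ have the form $p\,y_\lambda$, where the
polynomials $p\in R$ have no common factor.
\item[(ii)] The action of $W$ on $K$ extends to $\cA$ by $w(y_a)=y_{wa}$. We have
$w(y_\lambda)\in\C^\times y_{w\lambda}$ and $U\subset\cA^W$.
\end{itemize}
\end{lemma}

\begin{proof}
A monomial corresponds to a lattice path from $0$ to $\lambda$. By \eqref{eq-yy}, $p$ is a product of
equations of weight hyperplanes crossed at least twice by the path. Given a weight hyperplane, take
first the steps that do not move towards it and then the remaining ones. This path crosses it at most
once, and (i) follows.

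The relations above bring any monomial to a normal form, one for each $\lambda$. So they are defining
relations of $\cA$. They are permuted by $W$, which gives the action. The assertion on $y_\lambda$
follows from (i). The elements \eqref{eq-ek} are invariant: $C_k$ is invariant because the Weyl group of
an even row changes an even number of signs.
\end{proof}

\subsection{The flag order}
We work in the skew group ring $\cA*W$. For $h=t_\lambda w\in\widehat W$ put $y_h=y_\lambda w$. These
elements form a basis over $K$, and $y_hf=h(f)y_h$. We say that $c=\sum_hc_hy_h$ has a pole along a
hypersurface if some coefficient $c_h$ does.

Put $\partial=\sum_{w\in W}w\Delta^{-1}$. Recall that $R$ is free over $\Gamma$ with bases $f_i$ and $g_i$
such that $\partial(g_jf_i)=\delta_{ij}$ and $\sum_if_i\partial g_i=1$. Recall also that
$R\partial R=\End_\Gamma(R)$ is the nil-Hecke algebra. Define
\[
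F=RU\partial R=\bigoplus_{i,j}f_iU\partial g_j .
\]
Since $U$ commutes with $W$, we have
$(f_iu\partial g_j)(f_ku'\partial g_l)=\delta_{jk}f_iuu'\partial g_l$. Thus $F$ is a matrix algebra over
$U$ containing the nil-Hecke algebra. The functor $M\mapsto R\otimes_\Gamma M$ is an equivalence from
Gelfand--Tsetlin modules to $R$-locally finite $F$-modules, and
\begin{equation}\label{eq-weights}
\dim(R\otimes_\Gamma M)_x=|W_x|\,\dim M_x .
\end{equation}
As a left $R$-module, $F$ is a sum of copies of $R\otimes_\Gamma U$. So it is free, by Proposition
\ref{prop-free}.

\begin{proposition}\label{prop-F}
The algebra $F$ contains $y_h$ for every $h\in\widehat W$. Its elements have poles only along root
hyperplanes, and along every root hyperplane some element of $F$ has a pole.
\end{proposition}

\begin{proof}
The elements with poles only along root hyperplanes form a ring, by \eqref{eq-yy} and Lemma \ref{lem-A}.
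This ring contains $R$, $\partial$ and all $e_k$, so it contains $F$.

Since $F$ is free, $F=\bigcap_ZR_ZF$, where $R_Z$ runs over the local rings of the irreducible
hypersurfaces $Z\subset\ft$. By Lemma \ref{lem-A}(i), the first assertion follows once we show that
$y_a\in R_ZF$ for all $Z$ and all $a\in I_k$, $k<n$. Consider $c=e_k\partial\in F$. It is supported on the
elements $t_bw$, where $w\in W$ and $b\in I_k$, or $b=0$ if $k$ is odd. Its component of degree $t_a$ is
\[
q^{-1}y_a,\qquad q(x)=d_{-a}(x)\,\Delta(x-a).
\]
Let $h\neq t_a$ be in the support and let $f$ be a linear function. The operation $c\mapsto cf-h(f)c$
preserves $R_ZF$, removes the component of degree $h$, and multiplies the component of degree $t_a$ by
$t_a(f)-h(f)$. We can make this factor a unit of $R_Z$ unless $Z$ is a root hyperplane and $h=st_a$, where
$s$ is the reflection in $Z$. In that case we can make it an equation of $Z$.

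It thus suffices to check that $q$ vanishes on $Z$ when $st_a$ is in the support of $c$. In this case
$b=s(a)$ lies in $I_k\cup\{0\}$. If $b=a$, then $a\in Z$, and $\Delta(x-a)$ vanishes on $Z$. Otherwise $Z$
is the perpendicular bisector of $a$ and $b$. So it is $x_a=x_b$ with $b\neq\pm a$, or else $k$ is odd and
it is $x_a=0$ or $x_a=\half$. In each case $d_{-a}$ vanishes on $Z$.

If $c'\in F$ has a pole along a root hyperplane $Z$, then $y_hc'$ has a pole along $hZ$. Every root
hyperplane is $\widehat W$-conjugate to one passing through $0$, or to a hyperplane $x_a=\half$ with $a$ in
an odd row $k<n$. The Demazure operators have poles along those of the first kind, and $e_k\partial$ has a
pole along those of the second kind.
\end{proof}

\subsection{Classification of simple modules}
For $c\in F$, the bimodule $RcR$ lies in the finite sum $\sum_hRc_hy_h$. So it is finitely generated on both
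sides, that is, $R$ is a Harish-Chandra subalgebra of $F$. By the theorem of Drozd, Futorny and Ovsienko
\cite{DFO}, the functor $M\mapsto(M_x)_x$ is an equivalence from $R$-locally finite $F$-modules to
discrete modules over the category with objects $x\in\ft$ and morphisms
\[
\widehat F(x,x')=\varprojlim_N F/(\fm_x^NF+F\fm_{x'}^N).
\]
Here $\fm_x\subset R$ is the ideal of $x$, and discrete means that each vector at the object $x$ is killed by
a power of $\fm_x$.

Let $\widehat R_x$ be the completion of $R$ at $x$. The module $\widehat R_x\otimes_RF$ is a union of finitely
generated $\widehat R_x$-modules stable under right multiplication by $R$. So it is the direct sum of its
parts supported on the finite sets $\{h\mid hx'=x\}$, $x'\in\widehat Wx$. Each part is a direct summand of
finite rank of a free module. Hence it is finitely generated and free, and it equals $\widehat F(x,x')$.
In particular, $\widehat F(x,x')=0$ unless $x'\in\widehat Wx$. This gives the decomposition into the
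categories $\GT_\gamma$.

Let $S=\widehat R_\gamma$. Translation by $\gamma$ identifies it $\sW$-equivariantly with the completion of $R$
at $0$. For $\xi,\eta\in\Xi=\widehat W$ put
\[
H(\xi,\eta)=\widehat F(\xi^{-1}\gamma,\eta^{-1}\gamma),\qquad
\cL'(\xi,\eta)=S\otimes_RRy_{\xi^{-1}\eta},
\]
where $R$ maps to $S$ by $f\mapsto\xi(f)$. This map also identifies $\widehat R_{\xi^{-1}\gamma}$ with $S$.

\begin{proposition}\label{prop-U}
The modules $\cL'(\xi,\eta)$ form a separated system for the data of Section \ref{subsec-data}, and $H$ is a
twisted Galois order over it.
\end{proposition}

\begin{proof}
Multiplication in $F$ induces $S$-bilinear products on $\cL'$. An element $w\in\sW$ acts by
$f\otimes y\mapsto w(f)\otimes y$. By \eqref{eq-yy} and Lemma \ref{lem-A}, the factor in the product
$\cL'(\xi,\eta)\cL'(\eta,\zeta)$ is given by the weight hyperplanes separating $\eta(0)$ from both $\xi(0)$ and
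$\zeta(0)$. Those not passing through $\gamma$ contribute units. The others are the hyperplanes
$\mu=\mu(\gamma)$, where $\mu$ is a weight of $\bM$, and the side on which $\xi(0)$ lies is determined by the sign
of $\mu(x_\xi)$. This proves \eqref{eq-product}.

For $k\in J$, the element $y_{u_k}$ is a product of some $y_a$ with $a\in I_k$, an element of $W_k$, and a
rational function of the rows $k-1,k,k+1$. Such elements commute for different even $k$. So $\cL'$ is
separated.

The elements $h$ with $h\eta^{-1}\gamma=\xi^{-1}\gamma$ are the $\xi^{-1}w\eta$, $w\in\sW$, and $y_h$ generates
$\cL'(\xi,w\eta)$. This embeds $H$ into $Q\otimes_S(\cL'*\sW)$ compatibly with products. We have seen that
$H(\xi,\eta)$ is finitely generated and free. The rest of (O1), as well as (O2) and (O3), follows from
Proposition \ref{prop-F} by flat base change, because the root hyperplanes through $\gamma$ are the reflection
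hyperplanes of $\sW$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm-main1} and \ref{thm-main2}]
By Propositions \ref{prop-Ext} and \ref{prop-U} and Theorem \ref{thm-rigid}, $H$ is isomorphic to the
completion $S\otimes_RE$ of $E$. Hence $\GT_\gamma$ is equivalent to the category of $E$-modules on which the
augmentation ideal of $R^{\sW}$ acts locally nilpotently.

By Proposition \ref{prop-decomp} and \eqref{eq-copies}, we have
$\cF_\xi=\bigoplus_{L\in\Pi_\gamma}L\otimes V_{L,\xi}$ for graded vector spaces $V_{L,\xi}$, and every
$L\in\Pi_\gamma$ occurs for some $\xi$. So $E$ is Morita equivalent to $\mathbf E$. The objects $L$ are simple
objects of finite length in the heart of a $t$-structure, with endomorphism ring $\C$. Therefore
$\mathbf E_{<0}=0$ and $\mathbf E_0=\C^{\Pi_\gamma}$. Since $\mathbf E$ is finite over the central subalgebra
$R^{\sW}$, the augmentation ideal of $R^{\sW}$ acts locally nilpotently on a module if and only if
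$\mathbf E_{>0}$ does. This proves Theorem \ref{thm-main2}.

The simple modules of this kind are the simple $\mathbf E_0$-modules, one for each $L\in\Pi_\gamma$. The
corresponding $E$-module is $\xi\mapsto V_{L,\xi}$. Let $M(L)$ be the corresponding $U$-module. For
$x\in\gamma+\Lambda$ take $\xi=t_{\gamma-x}$, so that $\xi^{-1}\gamma=x_\xi=x$. By \eqref{eq-weights} and
\eqref{eq-copies},
\[
|W_x|\,\dim M(L)_x=\dim V_{L,\xi}=|W_x|\,[\cS_x:L].
\]
This proves Theorem \ref{thm-main1}.
\end{proof}

\subsection{Lifting of maximal ideals}
We first treat the characters for which no two entries of adjacent rows have sum or difference in
$\half+\Z$. Within each row they may be arbitrarily singular.

\begin{corollary}\label{cor-zero}
Suppose that $\bM=0$. Then $\GT_\gamma$ has exactly $2^{|J|}$ simple modules. Each of them has multiplicity
$|\sW^\circ|/|W_x|$ at every $x\in\gamma+\Lambda$.
\end{corollary}

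\begin{proof}
The heart of $\cC^G$ is the category of representations of $G/G^\circ\simeq(\Z/2)^J$. The object
$\cS_x=H^*(G/P_x)$ is a sum of $\dim H^*(G^\circ/P_x)=|\sW^\circ|/|W_x|$ shifts of the regular representation.
\end{proof}

For $n\geq5$, take $\gamma_4=(0,\half)$ and the other rows generic. We obtain two non-isomorphic simple modules
with the same Gelfand--Tsetlin multiplicities.

\begin{proof}[Proof of Theorem \ref{thm-main3}]
Take $\gamma=x$ and $\xi=1$. The lower bound holds since $\cS_x\neq0$. The duals of the nonzero spaces
$V_{L,\xi}$ are pairwise non-isomorphic simple right modules over $H(\xi,\xi)$. Each contains a nonzero vector
killed by the maximal ideal $\fm$ of $S$, and the sum of these vectors generates their direct sum. This direct
sum is therefore a quotient of $H(\xi,\xi)/\fm H(\xi,\xi)$, which has dimension $|\sW|$. Hence
\[
\sum_M\dim M_x\leq|\sW|/|W_x|\leq\prod_{k<n}|W_k| .
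\]
The second inequality holds because $\sW$ and $W_x$ have the same $n$-th factor. If all entries of $x$ are
integers and $W_x=1$, then $\bM=0$ and $\sW^\circ=\prod_{k<n}W_k$. Corollary \ref{cor-zero} shows that the bound
is attained.
\end{proof}

We end with an example in which the weight hyperplanes and the root hyperplanes interact.

\begin{example}
Let $n=4$. Take $\gamma_3\in\half+\Z$ and $\gamma_4=(p,q)$, where $p$ is a positive integer and $q$ and
$\gamma_2$ are generic. Then $G$ is the product of $Sp_2$ and a torus, and $\bM=T^*\C^2$. If $|x_3|<p$, the
Lagrangian $\bM_x^+$ is $G$-stable. In a suitable polarization, $\delta_x$ is the structure sheaf
$\mathcal O$ of $\C^2$, and $\cS_x=H^*(\mathbb P^1)\otimes\mathcal O$. If $|x_3|>p$, then $\delta_x$ is the delta
module of a line, and $\cS_x$ is the direct image from the blow-up of $\C^2$ at the origin. Up to shift it is
the sum of $\mathcal O$ and the delta module of the origin. So $\GT_\gamma$ has two simple modules. The first has
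multiplicity $2$ for $|x_3|<p$ and $1$ for $|x_3|>p$. The second has multiplicity $0$ for $|x_3|<p$ and $1$ for
$|x_3|>p$.
\end{example}

\end{document}
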